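\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\La}{\Lambda}
\newcommand{\oo}{\tilde o(1)}
\newcommand{\hE}{\widehat E}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Rates of convergence for coagulation-fragmentation]
{Sharp rates of convergence for coagulation-fragmentation processes with an arbitrary splitting measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the split-merge chains of Mayer-Wolf, Zeitouni and Zerner on partitions of unit mass, in which parts are split according to an arbitrary law $\si$. Excluding the periodic case, we show that the speed of convergence to equilibrium is determined by the tail of $\si$ at zero. From a finite partition, the Wasserstein distance to equilibrium after $n$ steps is $O(n^{-a})$ if and only if $\si[(0,x]]=O(x^a)$. This holds for every $a>0$, and for every regularly varying rate, however slow. If the tail of $\si$ is itself regularly varying, the distance is of exact order $\si[(0,1/n]]$. We also characterize the infinite partitions from which the same rate is achieved. Neither a density for $\si$ nor reversibility is assumed.
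\end{abstract}
\maketitle

\section{Introduction and statement of results}

Consider the set of partitions of a unit mass,
\[\Omega_1=\Big\{p=(p_i)_{i\ge1}:\ p_1\ge p_2\ge\dots\ge0,\ \sum_ip_i=1\Big\},\]
with the metric $|p-q|=\sum_i|p_i-q_i|$. Fix a probability measure $\si$ on $(0,1/2]$ and numbers $\beta_m,\beta_s\in(0,1]$. Mayer-Wolf, Zeitouni and Zerner \cite{MZZ} introduced the following Markov chain. Draw two indices $i,j$ independently with law $p$. If $i\ne j$, then with probability $\beta_m$ move to $M_{ij}p$, in which $p_i$ and $p_j$ are replaced by their sum. If $i=j$, then with probability $\beta_s$ move to $S_i^\xi p$, in which $p_i$ is replaced by the two {\it fragments} $\xi p_i$ and $(1-\xi)p_i$, where $\xi$ has law $\si$. Otherwise stay at $p$. We write $K=K_{\si,\beta_m,\beta_s}$ for the kernel, $S$ for the set of partitions with finitely many positive parts, and $\bar p=(1,0,\dots)$.

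An invariant probability measure on $\Omega_1$ always exists \cite[Theorem 6]{MZZ}. The main theorem of \cite{MZZ} says that for uniform $\si$ the Poisson-Dirichlet law of parameter $\theta=\beta_s/\beta_m$ is invariant, and is the only invariant measure in a class of analytic measures. (See \cite{Pit} for another proof of invariance.) For $\theta=1$ the analyticity assumption was removed by Diaconis, Mayer-Wolf, Zeitouni and Zerner \cite{DMZZ}. Schramm \cite{Sch} reproved this by a coupling, which extends to $\theta\le1$ \cite{GUW,BKLM}. For $\beta_m=\beta_s=1/2$, Tsilevich \cite{Ts} proved convergence from $\bar p$, and her character computation gives an error $O(1/n)$ for each fixed sampling probability. All of these works use the uniformity of $\si$. For general $\si$, uniqueness was proved in \cite{MZZ} when $\int x^{-1}d\si(x)<\infty$, in which case $\bar p$ is positive recurrent, and was conjectured there in all cases.

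Our subject is the quantitative form of this problem: how fast does the chain converge, for a given $\si$ and a given initial partition? We use the Wasserstein distance
\[d(\nu,\nu')=\sup\Big\{\int f\,d\nu-\int f\,d\nu':\ f:\Omega_1\to\mathbb R\text{ is $1$-Lipschitz}\Big\}.\]
The answer involves the tails
\[F(x)=\si[(0,x]]\qquad\text{and}\qquad Y(p,x)=\sum_{i:\,p_i\le x}p_i .\]
A {\it rate function} is a nonincreasing $\ell:[1,\infty)\to(0,\infty)$ which tends to $0$ and is regularly varying. That is, there is $a\ge0$ with $\ell(ut)/\ell(t)\to u^{-a}$ as $t\to\infty$, for all $u>0$. Every sequence tending to $0$ is $O(\ell(n))$ for some rate function: put $\ell(n_k)=2^{-k}$ along a rapidly growing sequence $n_k$, and interpolate $\log\ell$ linearly in $\log n$. Hence the results below apply to every $\si$.

The first result shows that the effect of a finite initial partition is always summable in time.

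\begin{theorem}{\bf (Loss of memory)}\label{memory}
Assume $(\beta_m,\beta_s)\ne(1,1)$, and let $\ell$ be a rate function with $F(1/n)=O(\ell(n))$. For all $p,q\in S$ there is $C<\infty$ such that, for all $n\ge1$ and all $1$-Lipschitz $f$,
\[\sum_{k\ge n}|K^kf(p)-K^kf(q)|\le C\ell(n).\]
\end{theorem}

Parts (b) and (c) of the next theorem are the main result.

\begin{theorem}{\bf (Rate of convergence)}\label{main}
Let $\si$ be arbitrary and assume $(\beta_m,\beta_s)\ne(1,1)$.

\noindent{\rm(a)} There is a unique invariant probability measure $\mu$ on $\Omega_1$, and $d_n(p):=d(K^n(p,\cdot),\mu)\to0$ for every $p\in\Omega_1$.

\noindent{\rm(b)} For every rate function $\ell$ and every $p\in\Omega_1$, any two of the following statements imply the third:
\begin{itemize}
\item[(i)] $F(1/n)=O(\ell(n))$;
\item[(ii)] $Y(p,1/n)=O(\ell(n))$;
\item[(iii)] $d_n(p)=O(\ell(n))$.
\end{itemize}
In particular, {\rm(i)} and {\rm(iii)} are equivalent for $p\in S$.

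\noindent{\rm(c)} If $F(1/n)\asymp\ell(n)$ and $Y(p,1/n)=o(\ell(n))$, then $d_n(p)\asymp\ell(n)$.
\end{theorem}

Here $\asymp$ means that the ratio stays between two positive constants for large $n$. For example, from a finite partition the distance is of order $n^{-a}$ if $F(x)\asymp x^a$, for any $a>0$. It is of order $1/\log n$ if $F(x)\asymp1/\log(1/x)$. The measure $\si$ may be purely atomic. The Poisson-Dirichlet laws belong to the case $a=1$. The excluded pair $(1,1)$ gives a periodic chain on $S$, for which convergence can fail; see Section \ref{remarks}.

The lower bound reflects the fact that parts much smaller than $1/n$ have had no time to accumulate. For the upper bound we must show that nothing else is slower. The difficulty is that a part of size $x$ survives for about $1/x$ steps and changes the transition probabilities of the other parts by about $x$ at each of them. Its total effect is therefore not small. We show that this effect is essentially a shift in time, and that shifts in time are cheap. The argument is organized as a contraction in a weighted Lipschitz seminorm, an idea taken from the proofs of Harris' theorem in \cite{HM,HMS}. The subgeometric Wasserstein theorem of \cite{But} assumes a metric in which the kernel is nonexpansive, and we do not know a suitable one here.

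Section \ref{pre} constructs the weight and bounds the mass of small parts. The contraction estimate is stated in Section \ref{contr} and is proved there and in Section \ref{small}. Both theorems are derived in Section \ref{rates}. Section \ref{remarks} discusses what remains open.

\section{Preliminaries}\label{pre}

Until Section \ref{remarks} we assume $\beta:=\beta_m\wedge\beta_s<1$. Put $\delta_j=2^{-j}$, $Y_j(p)=Y(p,\delta_j)$, and
\[\br{p,g}=\sum_ip_ig(p_i),\qquad Z_s(p)=\sum_ip_i^{1-s}.\]
We regard a partition as the list of its positive parts, in any order. One step from $p$ then chooses $(i,j)$ with probability $p_ip_j$ and applies a random linear map $\Phi_{ij}$, which is a merge, a split or the identity, and whose law does not depend on $p$. These maps contract the $\ell_1$ norm, so $K$ preserves the class of Lipschitz functions.

Let $(X_t)_{t\ge0}$ be the chain started at $p$, with parts $X_{t,k}$. The initial part $i$ is {\it intact} until the step $\tau_i$ at which it is first merged or split. The parts of $X_t$ which are not intact initial parts are {\it new}. Clearly $P[\tau_i>t]\le e^{-\beta p_it}$. From any state, the probability of creating a fragment of size at most $\delta\le1$ in one step is at most
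\[\psi(\delta):=\sup_{0<y\le1}yF(\delta/y).\]
Note that $\psi(\delta)\ge\delta$, and that $\psi(\delta)\to0$ as $\delta\to0$.

The following counting argument is in the spirit of \cite[Section 3]{Sch}.

\begin{lemma}\label{marks}
Mark $N$ parts of $p$. Let fragments of marked parts be marked, and let the result of a merge be marked if at least one of the two parts was. Let $D_t$ be the total mass of the marked parts of $X_t$ of size at most $\eta$. Then
\[\sum_{t<T}E[D_t^2]\le\beta^{-1}(N+3T\psi(\eta)).\]
\end{lemma}

\begin{proof}
The number of marked parts of size at most $\eta$ increases only when a fragment of size at most $\eta$ is created, and then by at most $2$. It decreases when two of these parts merge. This has conditional probability at least $\beta(D_t^2-\eta)$.
\end{proof}

We next construct a weight which penalizes partitions with much mass in small parts. Its expectation must stay comparable to its initial value for all times, although very small parts disappear only slowly.

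\begin{lemma}\label{weight}
Let $\lambda=\beta/64$ and $\eps\in(0,1/4)$. There is $c_0>0$ such that for every sufficiently large integer $J$ there is $W:\Omega_1\to[1,\infty)$ with the following properties.

\noindent{\rm(a)} Merging any family of parts does not increase $W$. If $q$ arises from $p$ by deleting some parts, adding $k$ parts, and enlarging $N$ parts by factors at most $1+\alpha$, then $W(q)\le e^{2\lambda(k+\alpha N)}W(p)$.

\noindent{\rm(b)} $E[W(X_t)^4]\le2W(p)^4$ for all $t$ and $p$.

\noindent{\rm(c)} $KW\le e^{c_0}W$ everywhere, and $KW\le e^{-3c_0}W$ on $\{Y_J>\eps\}$.
\end{lemma}

\begin{proof}
The sequence $h_j=2\delta_j+\int\min(\xi/\delta_j,\delta_j/\xi)\,d\si(\xi)$ is summable. Let $C_0=1+42/\beta$ and
\[e_j=\frac\eps4+\sum_{l\ge j}\big(C_0h_l+3\cdot2^{-l/2}\big),\qquad z_j=2^j(Y_j-e_j).\]
Take $J$ so large that $e_J\le\eps/2$, and set
\[V=\prod_{j\ge J}(1+e^{z_j}),\qquad W=V^\lambda.\]
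The product converges because $Y_j(p)\to0$. Merging increases no $z_j$. A part of size $x$ contributes $2^jx1_{x\le\delta_j}$ to $z_j$, and these contributions sum to at most $2$. This gives (a).

For (b) it suffices, by Jensen's inequality, to prove $K^tV\le2V$. Write $V=\sum_Iv_I$, where $I$ runs over the finite subsets of $\{J,J+1,\dots\}$ and $v_I=\exp\sum_{j\in I}z_j$. The expected increase of $z_j$ due to splits is at most
\[2^j\sum_{p_i>\delta_j}p_i^2\Big(\int \xi p_i1_{\xi p_i\le\delta_j}\,d\si(\xi)+\delta_j1_{p_i\le2\delta_j}\Big)\le(1-Y_j)h_j.\]
A split increases $\sum_{j\in I}z_j$ by at most $4$, and $e^u-1\le14u$ on $[0,4]$. So splits contribute at most $14v_I\sum_{j\in I}(1-Y_j)h_j$ to $Kv_I-v_I$.

If the smaller of two merging parts lies in $(\delta_{j+1},\delta_j]$, then $z_j$ drops by at least $1/2$. If $j\in I$, then $v_I$ loses at least a third of its value. Let $[k,l]$ be a maximal interval of integers in $I$. A merge of this kind with $j\in[k,l]$ has probability at least $\beta(1-Y_{l+1})(Y_k-Y_{l+1}-\delta_k)$, and these events are disjoint for different intervals. Hence $Kv_I-v_I\le v_I\sum_{[k,l]}\Gamma_{kl}$, where
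\[\Gamma_{kl}=\frac\beta3(1-Y_{l+1})\Big(C_0\sum_{j=k}^lh_j-Y_k+Y_{l+1}\Big).\]
Put $r_j=\beta2^{-j/2}/6$ and $\gamma_j=\exp(-2^{j/2})$, and let $J$ be large. If $z_k\ge-2^{k/2}$ and $z_{l+1}\le2^{l/2}$, then $Y_{l+1}\le1/2$, and the definition of $e_j$ gives $\Gamma_{kl}\le-\sum_{j=k}^lr_j$. Otherwise $v_I\le\gamma_kv_{I\setminus\{k\}}+\gamma_lv_{I\cup\{l+1\}}$, while $\Gamma_{kl}+\sum_{j=k}^lr_j\le1$. Therefore
\begin{equation}\label{linear}
Kv_I\le\Big(1-\sum_{j\in I}r_j\Big)v_I+\sum_{j\in I}\gamma_j\big(v_{I\triangle\{j\}}+v_{I\triangle\{j+1\}}\big).
\end{equation}
Fix $p$ and let $v_I^*=\sum_{I'}v_{I'}(p)\prod_{j\in I\triangle I'}\delta_j$. Then $v_I(p)\le v^*_I$ and $v^*_{I\triangle\{j\}}\le2^jv^*_I$. For large $J$ we have $\sum_{j\ge J}r_j\le1$ and $3\cdot2^j\gamma_j\le r_j$ for $j\ge J$. Thus \eqref{linear} and induction give $K^tv_I(p)\le v_I^*$ for all $t$ and $I$. Summing over $I$ yields $K^tV(p)\le V(p)\prod_{j\ge J}(1+\delta_j)\le2V(p)$.

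For (c), note that splits contribute at most $e^4\psi(\delta_J)W$ to $KW-W$. Suppose $Y_J>\eps$, and let $k$ be the first index $\ge J$ with $z_k<0$. Then $Y_k<\eps/2$, so the parts in $(\delta_k,\delta_J]$ have mass at least $\eps/2$. Two of them merge with probability at least $\beta(\eps^2/4-\delta_J)\ge\beta\eps^2/8$. Such a merge lowers some $z_j\ge0$ by at least $1/2$, and so multiplies $V$ by at most $0.81$. Take $4c_0=(1-0.81^\lambda)\beta\eps^2/8$, and $J$ so large that $e^4\psi(\delta_J)\le c_0$.
\end{proof}

We always take $J$ so large that also $\psi(\delta_J)\le\eps$. A part is {\it small} if its size is at most $\delta_J$, and {\it large} otherwise. A partition is {\it dusty} if $Y_J>\eps$, and {\it clean} otherwise. By H\"older's inequality, for any random variable $U\ge0$,
\begin{equation}\label{holder}
\hE_t[U]:=\frac{e^{\beta p_it/4}}{W(p)}\,E[W(X_t)U;\ \tau_i>t]\ \le\ 2\|U\|_2 .
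\end{equation}
In the notation $\hE_t$, the index $i$ is any initial part. We also allow $p_i=0$ and $\tau_i=\infty$, which removes the restriction. All bounds on $\hE_t$ are uniform in this choice.

\begin{lemma}\label{dust}
Let $Y_l^*=\sup_t\hE_t[Y_l(X_t)]\le2$. For every nonincreasing $g\ge0$ on $(0,1]$ with $\br{p,g}<\infty$,
\begin{equation}\label{dust1}
\hE_t\big[(\br{X_t,g}-\br{p,g})_+\big]\le 2\sup_{y>\delta_J}g(y)+C'\sum_{l\ge0}Y_l^*\delta_l\int g(\delta_{l+1}\xi)\,d\si(\xi).
\end{equation}
If $s\ge0$ and $\int\xi^{-s}d\si(\xi)<\infty$, then
\begin{equation}\label{dust2}
Y_l^*\le C'Z_s(p)\,\delta_l^s\qquad(l\ge0).
\end{equation}
The constants $C'$ may depend on $\eps,J,s$, but not on $p,t,g,l$.
\end{lemma}

\begin{proof}
Say that a given part {\it lingers} as long as the part containing it remains small and is not split. Let $L_t$ be the event that an initial part of size $y$ lingers until time $t$. At each clean time, a lingering part merges with a large one with conditional probability at least $\beta y$. So the probability that $L_t$ occurs and at least half of the times before $t$ are clean is at most $e^{-\beta yt/2}$. By Lemma \ref{weight}(c), the expectation of $W(X_t)$ on the event that at least half of these times are dusty is at most $e^{-c_0t}W(p)$. With Lemma \ref{weight}(b) we get $E[W(X_t);L_t]\le3W(p)e^{-2cyt}$ for some $c=c(\eps)>0$. Also $E[W(X_t);\tau_i>t]\le2W(p)e^{-\beta p_it/2}$. By the Cauchy--Schwarz inequality,
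\begin{equation}\label{linger}
\hE_t[1_{L_t}]\le3e^{-cyt}.
\end{equation}

Now follow each element of mass. If its part has never been split, that part has only grown. Otherwise, either its part at time $t$ is large, or the last fragment to which it belonged still lingers. Hence
\[\br{X_t,g}\le\br{p,g}+\sup_{y>\delta_J}g(y)+\sum yg(y),\]
where the sum is over the sizes of all fragments created so far which linger until time $t$. Step $v+1$ splits a part in $(\delta_{l+1},\delta_l]$ with conditional probability at most $\delta_lY_l(X_v)$. By the Markov property, \eqref{linger} and Lemma \ref{weight}(a), the $\hE_t$-expectation of the sum is at most
\[C'\sum_{l\ge0}Y^*_l\delta_l\int g(\delta_{l+1}\xi)\sum_{\zeta\in\{\xi,1-\xi\}}\ \sum_{v<t}\delta_l\zeta\, e^{-c\delta_{l+1}\zeta(t-v-1)}\,d\si(\xi).\]
The sum over $v$ is bounded by a constant, and \eqref{dust1} follows.

For \eqref{dust2} assume $Z_s(p)<\infty$, and first restrict all suprema to $t\le T$. Then $A=\sup_lY_l^*\delta_l^{-s}$ is finite, since $KZ_s\le C'Z_s$. Apply \eqref{dust1} to $g=1_{(0,\delta_j]}$ for $j\ge J$, and use $F(x)\le C'x^s$. For $j<J$ use $Y_j^*\le2$. This gives
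\[A\le C'Z_s(p)+C'\sum_{l\ge0}\delta_l\min(A,2\delta_l^{-s}).\]
For a fixed large $l_0$, the terms with $l\ge l_0$ contribute at most $A/2$. Since $Z_s\ge1$, we get $A\le C'Z_s(p)$, uniformly in $T$.
\end{proof}

\section{A contraction estimate}\label{contr}

In this section and the next, $\ell$ is a rate function of index $-a$ with $F(1/n)=O(\ell(n))$. The constants $C,c$ depend only on $\si,\beta_m,\beta_s,\ell$. In particular they do not depend on $\eps$ or $J$. We use Potter's bounds \cite[Theorem 1.5.6]{BGT}: for each $\gamma>0$,
\begin{equation}\label{potter}
\ell(u)\le C_\gamma(t/u)^{a+\gamma}\ell(t)\quad(1\le u\le t),\qquad \ell(t)\le C_\gamma t^{-a+\gamma}.
\end{equation}
Put $s=(a-1/4)_+$, so that $\int\xi^{-s}d\si(\xi)<\infty$. Let $\rho\in(0,1)$ be a small parameter and $\La>1$ a large one. For $n\ge1$ define
\begin{gather*}
\chi_n(x)=(1+nx)^{-a-1}+\ell(n)x^{-s},\qquad b_n(p)=\La\br{p,\chi_n}+\La^2\ell(n),\\
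\om_n(p)=1\wedge b_n(p),\qquad\om_n(p,x)=1\wedge(b_n(p)+\chi_n(x)).
\end{gather*}
For integers $n\le0$ let $\om_n\equiv1$. The function $\chi_n$ is decreasing, so merging does not increase $b_n$. Also $\chi_n(x/2)\le C\chi_n(x)$.

Call a function on $S$ {\it smooth} if it is Lipschitz, and continuously differentiable on each open simplex of partitions with a given number of parts. For smooth $g$, let $\|g\|_n$ be the least $H$ such that
\begin{equation}\label{norm}
\left.\begin{array}{r}|g(M_{ij}p)-g(p)|\\[2pt] p_i\,|(\partial_i-\partial_j)g(p)|\end{array}\right\}\le H\,(p_i+\rho)\,W(p)\,\om_n(p,p_i)
\end{equation}
for all $p\in S$ and $i\ne j$ with $0<p_i\le p_j$.

\begin{prop}\label{key}
One can choose $\eps,J,\rho,\La$ and $H_0<1$ so that the following holds. Let $w_n,f_n$, for integers $n\le N$, be smooth functions which vanish for all sufficiently negative $n$ and satisfy
\[w_n=Kw_{n-1}+f_n .\]
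Assume that $f_n=0$ for $n\ge1$, and that $\sup|f_n|$ and the Lipschitz constant of $f_n$ are at most $1/\La$. If $\sup_{n\le N}\|w_n\|_n\le1$, then $\sup_{n\le N}\|w_n\|_n\le H_0$.
\end{prop}

We assume the hypotheses of the proposition until the end of Section \ref{small}. The {\it cost} of passing from one partition to another is the absolute change of the function $w_k$ under discussion.

Two kinds of error terms will occur. We write $o(1)$ for a quantity which tends to $0$ as $\La\to\infty$, all other parameters being fixed. We write $\oo$ for a quantity with $\lim_{\rho\to0}\limsup_{\La\to\infty}|\oo|=0$. Both are uniform in $n$, in $p$ and in the functions $w_k,f_k$. Note that $o(1)=\rho\cdot\oo$.

We begin with the behavior of the weights along the chain. For $n\ge1$, let $Q_t$ be the sum of $\chi_n(X_{t,k})$ over the new parts of $X_t$, and put
\[\Xi_t=\frac{b_n(p)}\La+\La\big(\br{X_t,\chi_n}-\br{p,\chi_n}\big)_++\frac{Q_t}{1+t}.\]
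Thus
\begin{equation}\label{xi}
b_n(X_t)\le b_n(p)+\Xi_t,\qquad\br{X_t,\chi_n}\le\Xi_t,\qquad Q_t\le(1+t)\Xi_t.
\end{equation}

\begin{lemma}\label{excess}
{\rm(a)} For every part $i$,
\begin{align*}
p_i\int\big(b_n(S_i^\xi p)-b_n(p)\big)\,d\si(\xi)&=o(1)\,b_n(p),\\
p_i\int\chi_n(\xi p_i)\,d\si(\xi)&=o(1)\big(b_n(p)+\chi_n(p_i)\big).
\end{align*}
{\rm(b)} $\hE_t[\Xi_t]=o(1)\,b_n(p)$, uniformly in $t\ge0$.
\end{lemma}

\begin{proof}
A dyadic decomposition and \eqref{potter} give $\int(1+t\xi)^{-a-1}d\si(\xi)\le C\ell(t\vee1)$. Using \eqref{potter} again,
\begin{equation}\label{star}
x\int\chi_n(\xi x)\,d\si(\xi)\le C\ell(n)\,x^{1/2-a}\qquad(0<x\le1).
\end{equation}
Since $a-1/2<s$, for every $\gamma>0$ the right side is at most $\gamma\chi_n(x)+C_\gamma\ell(n)$. Hence it is $o(1)(\chi_n(x)+\La\ell(n))$. The split $S_i^\xi$ increases $b_n$ by at most $\La p_i\chi_n(\xi p_i)$, so (a) follows.

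By Lemma \ref{dust} and \eqref{star}, for every $\gamma>0$,
\begin{align*}
\hE_t\big[(\br{X_t,\chi_n}-\br{p,\chi_n})_+\big]&\le C'\ell(n)\sum_{l\ge0}\delta_l^{1/2-a}\min(1,Z_s(p)\delta_l^s)\\
&\le\ell(n)\big(\gamma Z_s(p)+C'_\gamma\big).
\end{align*}
This is $o(1)b_n(p)/\La$, because $\ell(n)Z_s(p)\le b_n(p)/\La$ and $\ell(n)\le b_n(p)/\La^2$. The sum $Q_t$ increases only through splits and through merges of two intact parts. By \eqref{star}, the positive part of its increment has conditional mean at most $2\br{p,\chi_n}+C\br{X_t,\chi_n}$. The Markov property and \eqref{holder} then give $\hE_t[Q_t]\le C'tb_n(p)/\La$.
\end{proof}

If $\om_n(p)<1$ then $\ell(n)<\La^{-2}$, which forces $n\to\infty$ as $\La\to\infty$. Hence $\om_{n-1}\le(1+o(1))\om_n$. Also $\om_k\le C\om_n$ for $n/2\le k\le n$. Lemmas \ref{weight} and \ref{excess}(a) now show that, for dusty $p$,
\begin{equation}\label{drift}
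E[W(X_1)\om_{n-1}(X_1,x)]\le(e^{-3c_0}+o(1))\,W(p)\om_n(p,x),
\end{equation}
and likewise without the argument $x$. A split is the inverse of a merge, so together with \eqref{norm} they also give, for all $p$,
\begin{equation}\label{row}
R_i(w_n,p):=\sum_jp_jE|w_n(\Phi_{ij}p)-w_n(p)|\le C(p_i+\rho)W(p)\om_n(p,p_i).
\end{equation}
Here we used $\chi_n(p_i\wedge p_j)\le\chi_n(p_i)+\chi_n(p_j)$. Comparing each part with the largest one, we get for $\sum_ku_k=0$
\begin{equation}\label{deriv}
|\partial_uw_n(p)|\le W(p)\sum_k|u_k|(1+\rho/p_k)\,\om_n(p,p_k).
\end{equation}
Similarly, merging a family of parts into one costs at most
\begin{equation}\label{family}
W(p)\sum(p_k+\rho)\,\om_n(p,p_k),
\end{equation}
where the sum is over the family with its largest member omitted.

From now on, given $n$ and the initial state $p\in S$, we write
\[b=\om_n(p),\qquad B=W(p)\,b,\qquad\chi=\chi_n.\]
If $b=1$, all the weights $\om_k$ are at most $b$, and we redefine $\chi$ and $\Xi_t$ to be $0$. For fixed $T$ and large $\La$ we then have, in either case,
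\begin{equation}\label{local}
\om_k(X_t,y)\le C(b+\Xi_t+\chi(y))\qquad(n-T\le k\le n).
\end{equation}
For these $k$, the supremum and the Lipschitz constant of $f_k$ are $o(1)B$.

Let $N_t\le4t$ be the number of new parts of $X_t$ plus the number of initial parts which are no longer intact. At most $2\cdot2^J$ of these are large. The number of small ones increases only when a small intact part is merged or split, or a small fragment is created. This has conditional probability at most $2Y_J(p)+\eps$ at each step. Hence
\begin{equation}\label{count}
\|N_t\|_2\le C(2^J+t\vt(p)),\qquad\text{where }\vt(p):=(Y_J(p)+\eps)^{1/2}.
\end{equation}
Merging the new parts of $X_T$ gives the same partition as merging, in $p$, the parts which are no longer intact. The sum of $\chi$ over the latter has mean at most $2Tb/\La$. So \eqref{family} and Lemma \ref{excess}(b) give, for fixed $T$,
\begin{equation}\label{path}
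|w_{n-T}(X_T)-w_{n-T}(p)|\le Cb\,(W(p)+W(X_T))(1+\rho N_T)+U
\end{equation}
with $U\ge0$ and $E[U]=o(1)B$.

Let $\dot w_n=w_n-w_{n-1}=(K-1)w_{n-1}+f_n$. Averaging \eqref{row} over $i$ gives the first of the relations
\begin{equation}\label{dot}
|\dot w_n(p)|\le CB,\qquad\dot w_n=K\dot w_{n-1}+f_n-f_{n-1}.
\end{equation}
The next lemma says that at a typical time every move which is not too unlikely is cheap.

\begin{lemma}\label{mart}
Fix integers $L\le T$ and $\kappa>0$. Let $X_t^*\in S$ and $l_t\in\{0,\dots,L\}$ be functions of $X_t$ with $K^{l_t}(X_t,\{X_t^*\})\ge\kappa$. Then
\[\frac1T\sum_{t<T}E|w_{n-t-l_t}(X^*_t)-w_{n-t}(X_t)|\le\Big(\frac{CL}{\kappa\sqrt T}+\oo\Big)B.\]
The same holds for $\dot w$, with $o(1)$ in place of $\oo$.
\end{lemma}

\begin{proof}
By \eqref{path}, $w_{n-2T}(X_{2T})$ is the sum of a constant, a variable with $L^2$ norm at most $CB$, and a variable with $L^1$ norm $\oo B$. For $t\le2T$, its conditional expectation given the first $t$ steps is $w_{n-t}(X_t)+o(1)B$. Use orthogonality of martingale increments for the $L^2$ term, and the triangle inequality for the $L^1$ term. This gives
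\[\sum_{t<2T}E|w_{n-t-1}(X_{t+1})-w_{n-t}(X_t)|\le(C\sqrt T+\oo)B.\]
Now $\kappa|w_{n-t-l_t}(X_t^*)-w_{n-t}(X_t)|$ is at most the conditional expectation of the sum of the next $L$ absolute increments. The claim for $w$ follows. For $\dot w$, replace \eqref{path} by $|\dot w_{n-2T}(X_{2T})|\le CW(X_{2T})(b+\Xi_{2T})$.
\end{proof}

We can now bound the cost of a shift in time. This is the only place where $\beta<1$ is used.

\begin{lemma}\label{time}
$|\dot w_n(p)|\le(C\rho\sqrt\eps+o(1))B$ for all $p\in S$.
\end{lemma}

\begin{proof}
First let $p$ be clean. From a state with a part larger than $\eta$, the chain returns to the same state in exactly $l$ steps with probability at least some $\kappa(\eta)>0$, for both $l=2$ and $l=3$. Indeed, it can split that part, stay put once if $l=3$, and merge the two fragments. Apply Lemma \ref{marks} with the large parts of $p$ marked. It shows that the probability that $X_t$ has no part larger than $\eta$, averaged over $t<T$, is at most $C(2^J/T+\psi(\eta))$. By \eqref{dot},
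\[\dot w_{n-l}(p)-\dot w_n(p)=\frac1T\sum_{t<T}E[\dot w_{n-t-l}(X_t)-\dot w_{n-t}(X_t)]+o(1)B.\]
On the event that $X_t$ has a part larger than $\eta$, use Lemma \ref{mart} with $X_t^*=X_t$. On its complement use \eqref{dot} and \eqref{holder}. The right side is then at most
\[C\Big(\frac1{\kappa(\eta)\sqrt T}+\big(2^J/T+\psi(\eta)\big)^{1/2}+o(1)\Big)B\]
in absolute value. As $T$ and $\eta$ are arbitrary, $\dot w_{n-l}(p)-\dot w_n(p)=o(1)B$ for $l=2,3$. Taking differences and iterating, the same holds for every fixed $l\ge1$. Thus, for fixed $T$,
\begin{align*}
T\dot w_n(p)&=w_n(p)-w_{n-T}(p)+o(1)B\\
&=E[w_{n-T}(X_T)-w_{n-T}(p)]+o(1)B.
\end{align*}
By \eqref{path} and \eqref{count}, $|\dot w_n(p)|\le(C2^J/T+C\rho\sqrt\eps+o(1))B$. Since $T$ is arbitrary, the claim holds for clean $p$.

Let $A\le C$ be the supremum of $|\dot w_n(p)|/B$ over all $n$ and $p$. For dusty $p$ this ratio is at most $e^{-3c_0}A+o(1)$, by \eqref{dot} and \eqref{drift}. Hence $A\le C\rho\sqrt\eps+o(1)$.
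\end{proof}

Next we treat \eqref{norm} for parts of size bounded below. Differentiating $w_n=Kw_{n-1}+f_n$ in a direction $u$ with $\sum_k u_k=0$ gives
\begin{equation}\label{grad}
|\partial_uw_n(p)|\le E|\partial_{\Phi u}w_{n-1}(X_1)|+2\sum_k|u_k|R_k(w_{n-1},p)+|\partial_uf_n(p)|,
\end{equation}
where $\Phi$ is the linear map applied in the first step. The middle term comes from the derivative of the probabilities $p_ip_j$.

\begin{lemma}\label{macro}
Fix $\delta>0$. If $i\ne j$ and $p_i,p_j\ge\delta$, then
\[|w_n(M_{ij}p)-w_n(p)|=\oo B,\qquad|(\partial_i-\partial_j)w_n(p)|=\oo B.\]
Moreover, uniformly over all parts $k$,
\begin{equation}\label{row2}
R_k(w_n,p)=\oo\,W(p)\om_n(p,p_k).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\gamma\in(0,1)$, and choose $\eta$ with $\psi(\eta)\le\gamma^2$. Let $X_t^*$ be obtained from $X_t$ by merging all parts larger than $\eta$. Lemma \ref{mart} applies with $L=\lceil1/\eta\rceil$ and $\kappa=(\beta\eta^2)^L$. Put $\alpha_0=(\delta\wedge\eta)/2$, and recursively
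\[T_k=\big\lceil\gamma^{-2}\max(1/\alpha_k,L^2/\kappa^2)\big\rceil,\qquad\alpha_{k+1}=\gamma/T_k<\alpha_k.\]
For some $k\le1/\gamma$, the parts of $p$ in $(\alpha_{k+1},\alpha_k]$ have total mass at most $\gamma$. Take $T=T_k$, mark the parts larger than $\alpha_k$, and let $p^\circ$ be the partition obtained by merging them. At most $2T$ unmarked initial parts cease to be intact by time $T$. Their total mass is at most $\gamma+2T\alpha_{k+1}=3\gamma$.

For $t<T$, let $X_t^\circ$ be obtained from $X_t$ by merging all parts which are marked or new. It arises from $p^\circ$ by adding parts of total mass at most $3\gamma$ to the merged part. It also arises from $X_t^*$ by merging a family whose members, apart from the largest, have total mass at most $D_t+3\gamma$, with $D_t$ as in Lemma \ref{marks}. Each family has at most $1/\alpha_k+2T$ members, so the terms of \eqref{family} containing $\rho$, $\chi$ or $\Xi_t$ have mean $\oo B$. Hence
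\[E|w_n(X_t^*)-w_n(p^\circ)|\le C(\gamma+\|D_t\|_2+\oo)B.\]
By Lemma \ref{marks}, the average of $\|D_t\|_2$ over $t<T$ is at most $C\gamma$. By Lemma \ref{time}, $E|w_{n-t-l_t}(X_t^*)-w_n(X_t^*)|=\oo B$. Since $w_n(p)=E[w_{n-t}(X_t)]+o(1)B$, Lemma \ref{mart} yields
\[|w_n(p)-w_n(p^\circ)|\le(C\gamma+\oo)B.\]
The same argument applies to $M_{ij}p$, with the same $k$ and the same $p^\circ$. As $\gamma$ is arbitrary, the first claim follows.

For $p_i<\delta$, the factor $p_i+\rho$ in \eqref{norm} is at most $\delta+\rho$. Since $\delta$ is arbitrary, every merge with $p_i\le p_j$ therefore costs $\oo W(p)\om_n(p,p_i)$. Repeating the derivation of \eqref{row} gives \eqref{row2}.

It remains to bound the derivative. Let $\mathbf e_k$ denote the unit vectors, and let $u_t$ be the image of $\mathbf e_i-\mathbf e_j$ under the first $t$ steps. Mark only the parts $i$ and $j$. Then $u_t$ has sum $0$, is supported on the at most $t+2$ marked parts, and satisfies $|u_{t,k}|\le X_{t,k}/\delta$. Its $\ell_1$ norm $|u_t|$ is nonincreasing, with $|u_0|=2$. Iterate \eqref{grad}, and use \eqref{row2}, \eqref{deriv}, \eqref{local} and Lemma \ref{excess}(b). For each fixed $T$ this gives
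\begin{equation}\label{uT}
|(\partial_i-\partial_j)w_n(p)|\le\big(C\,E[|u_T|^2]^{1/2}+\oo\big)B.
\end{equation}
Let $\eta>0$ now be arbitrary. On the parts larger than $\eta$, the positive and the negative part of $u_t$ each have mass at least $|u_t|/2-D_t/\delta$. A merge of parts $k,l$ with $u_{t,k}>0>u_{t,l}$ lowers $|u_t|$ by $2\min(u_{t,k},-u_{t,l})$. So the conditional mean of $|u_t|-|u_{t+1}|$ is at least $\beta\eta^2(|u_t|/2-D_t/\delta)$. Summing over $t<T$ and using Lemma \ref{marks},
\[E|u_T|\le\frac C{\eta^2T}+\frac C\delta\Big(\frac1T+\psi(\eta)\Big)^{1/2}.\]
This can be made arbitrarily small, and \eqref{uT} completes the proof.
\end{proof}

\section{The influence of a small part}\label{small}

Fix $x_0\le\eps2^{-J}$. We now treat \eqref{norm} for $p_i\le x_0$. The idea is to take mass from the small part and to spread it proportionally over nearly all other parts. This multiplies their sampling probabilities by a common factor. It thus acts as a change of speed, to which Lemma \ref{time} applies.

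\begin{lemma}\label{spread}
Let $p\in S$ have a part labelled $0$ of size $x\le x_0$, and a large part labelled $1$. Put $\om=\om_n(p,x)$. Then
\begin{align}
|w_n(M_{01}p)-w_n(p)|&\le(C\vt(p)+\oo)\,(x+\rho)W(p)\om,\label{sp1}\\
x|(\partial_0-\partial_1)w_n(p)|&\le(C\vt(p)^{1/2}+\oo)\,(x+\rho)W(p)\om.\label{sp2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{norm} we may assume $Y_J(p)\le1/4$. We remove a mass $m$ from part $0$. The argument is first run with $m=x$, which proves \eqref{sp1}. It is then run with $0<m\le x/2$, using \eqref{sp1}.

\smallskip\noindent 1) {\it A comparison process.}
Let $\tau=\tau_0$. For $t<\tau$, call the small intact parts other than $0$ {\it dormant}, and write $\sum'$ for a sum over them. The remaining parts other than $0$ are {\it active}. They have total mass $A\ge3/4$, and their number is at most $2^J+\min(N_t,2t)$. By \eqref{xi}, the sum of $\chi$ over them is at most $(2^J+1+t)\Xi_t$. Let $\pi_t$ be the vector equal to $X_t/A$ on the active parts and to $0$ elsewhere, and put
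\[q_t=X_t+m(\pi_t-\mathbf e_0).\]
Write $w=w_{n-t-1}$, and let $\Phi$ be the map applied to $X_t$ at step $t+1$. Let $r$ be the symmetric bilinear form with entries $r_{ij}=E[w(\Phi_{ij}q_t)]-w(q_t)$. If $m=x$, then $r_{0j}=0$. We have
\[Kw(q_t)=w(q_t)+r(q_t,q_t),\]
whereas the conditional mean of $w(\Phi q_t)$ is $w(q_t)+r(X_t,X_t)$. Telescoping gives
\begin{equation}\label{tele}
|w_n(p)-w_n(q_0)|\le\sum_{t\ge0}E[\Delta_t^1+\Delta_t^2+\Delta_t^3;\ \tau>t],
\end{equation}
where
\begin{align*}
\Delta_t^1&=|f_{n-t}(X_t)-f_{n-t}(q_t)|+|r(q_t,q_t)-r(X_t,X_t)|,\\
\Delta_t^2&=|w(\Phi q_t)-w(q_{t+1})|\,1_{\tau>t+1},\\
\Delta_t^3&=|w(\Phi q_t)-w(X_{t+1})|\,1_{\tau=t+1}.
\end{align*}

\smallskip\noindent 2) {\it The weights.}
Every partition $q$ used below arises from $X_t$ or $X_{t+1}$ by three kinds of changes. Active parts are enlarged by factors at most $1+2x$. The largest active part may receive a further mass at most $x$, which is at most $C(1+xt)$ times its size. Finally, part $0$ is removed, or at most two parts shrink by at most a half. Put
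\[G_t=(1+xt)^{a+2}e^{\beta xt/8}\,W(X_t).\]
By Lemma \ref{weight}(a) and \eqref{xi}, for $k\in\{n-t,n-t-1\}$,
\begin{equation}\label{G}
W(q)\,\om_k(q,y)\le CG_t\,(\om+\Xi_t+\chi(y)).
\end{equation}
For $t+1>n/2$ this holds because then $1\le C(1+xt)^{a+1}\om$. The term $\chi(y)$ can be dropped if $y\ge x/2$.

There is one exception to \eqref{G}: $q$ may come from $X_{t+1}$ after a part, of size $z$ say, has just been split. By Lemma \ref{excess}(a), we may still use \eqref{G} when averaging over $\xi$, with $\chi(z)$ in place of the value of $\chi$ at the fragments. The price is that this step is counted with weight $z(z+o(1))$ instead of $z^2$. We do so without further comment.

We claim that the conditional mean of $\Delta^1_t+\Delta^2_t+\Delta^3_t$, given the first $t$ steps, is at most
\begin{equation}\label{claim}
CmG_t\,(\om H_t+\Xi_tH_t'),
\end{equation}
where
\begin{align*}
H_t&=(x+\rho)\big(\sqrt\eps+Y_J(X_t)+\vt(X_t)1_{m<x}+\oo\big)+\rho x(2^J+N_t)\\
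&\qquad+{\sum}'p_i\big(p_i+\rho+\rho p_i(2^J+t)\big),\\
H_t'&=1+xt+{\sum}'p_i^2(2^J+t).
\end{align*}
Note that $H_t\le CH'_t$.

\smallskip\noindent 3) {\it The term $\Delta^1_t$.}
The difference of the $f$'s is at most $(2m/\La)1_{t\ge n}$, which is $o(1)mG_t\om$. Let $\alpha=A/(A+m)$ and $v=X_t-\alpha q_t$. The vector $v$ vanishes on the active parts. Moreover $0\le v_i\le2mp_i$ for dormant $i$, and $0\le v_0\le2m$. By bilinearity,
\[r(q_t,q_t)-r(X_t,X_t)=(1-\alpha^2)\,r(q_t,q_t)-r(v,X_t+\alpha q_t).\]
Here $r(q_t,q_t)=\dot w_{n-t}(q_t)-f_{n-t}(q_t)$. So Lemma \ref{time} bounds the first term by $CmG_t(\rho\sqrt\eps+o(1))(\om+\Xi_t)$.

The second term is at most $C\sum_iv_iR_i(w,q_t)$, where $i=0$ is absent if $m=x$. By \eqref{row}, the dormant parts contribute at most
\[CmG_t\,{\sum}'p_i(p_i+\rho)(\om+\Xi_t+\chi(p_i)),\]
and $\sum'p_i\chi(p_i)\le\Xi_t$. If $m\le x/2$, we bound $R_0(w,q_t)$ by \eqref{sp1} for merges with large parts, and by \eqref{norm} for all other moves. The latter have total weight at most $CY_J(X_t)+o(1)$. Since $Y_J(q_t)\le2Y_J(X_t)$, we get
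\[R_0(w,q_t)\le CG_t(x+\rho)\big((\vt(X_t)+\oo)\,\om+\Xi_t\big).\]
All these terms are covered by \eqref{claim}.

\smallskip\noindent 4) {\it The term $\Delta^2_t$.}
We have $q_{t+1}-\Phi q_t=m(\pi_{t+1}-\Phi\pi_t)$. This vanishes unless a dormant part is merged or split. In that case let $u$ be the restriction of $X_t$ to the one or two dormant parts involved. Then
\[\pi_{t+1}-\Phi\pi_t=\frac{\Phi u-|u|\,\Phi\pi_t}{A+|u|}.\]
Integrate \eqref{deriv} along the segment from $\Phi q_t$ to $q_{t+1}$. Each dormant part $i$ involved contributes at most $CmG_t$ times
\[(p_i+\rho)(\om+\Xi_t+\chi(p_i))+p_i\big(1+\rho(2^J+t)\big)(\om+\Xi_t)+p_i(2^J+t)\Xi_t.\]
Part $i$ is involved with probability at most $2p_i$. So this too is covered by \eqref{claim}.

\smallskip\noindent 5) {\it The term $\Delta^3_t$.}
Let $*$ label the largest active part of $X_t$. Then $1/X_{t,*}\le2(2^J+N_t)$ and $\chi(X_{t,*})\le2\Xi_t$. We pass from $\Phi q_t$ to $X_{t+1}$ through
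\[q'=\Phi\big(X_t+m(\mathbf e_*-\mathbf e_0)\big).\]
To reach $q'$, move the mass $m\pi_{t,k}$ from each active part $k$ to part $*$. Use Lemma \ref{macro} for large $k$ and \eqref{norm} for small $k$. The cost is at most
\[CmG_t\Big(\big(Y_J(X_t)+\oo+\rho(2^J+N_t)\big)(\om+\Xi_t)+(2^J+t)\Xi_t\Big).\]
It is incurred with probability at most $2x$.

Now compare $q'$ with $X_{t+1}$. Suppose part $0$ was sampled together with part $j$, where $j=0$ means a split. This has probability at most $2xX_{t,j}$. If $j$ is large, we move a mass $m$ between two large parts, at cost $\oo\,mG_t(\om+\Xi_t)$. If $j$ is small, the cost is at most
\[CmG_t\big(1+\rho/x+\rho(2^J+N_t)\big)\big(\om+\Xi_t+\chi(X_{t,j})\big).\]
For $m=x$ this holds because $q'$ and $X_{t+1}$ are each one merge or split away from $X_t$. For $m\le x/2$ it follows by integrating \eqref{deriv}. Summing over $j$, and using $\br{X_t,\chi}\le\Xi_t$, completes the proof of \eqref{claim}.

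\smallskip\noindent 6) {\it Summation.}
By \eqref{holder} and Lemma \ref{excess}(b),
\begin{align*}
E[G_tU;\tau>t]&\le CW(p)e^{-cxt}\|U\|_2,\\
E[G_t\Xi_t;\tau>t]&=o(1)W(p)\om\, e^{-cxt}.
\end{align*}
If we also require that part $i$ is still dormant, the factor $e^{-cxt}$ improves to $e^{-c(x\vee p_i)t}$. Since $2^J\le\eps/x$, we have $p_i\sum_t(2^J+t)e^{-c(x\vee p_i)t}\le C/x$. Hence
\[\sum_tE[G_t\Xi_tH'_t;\tau>t]=o(1)W(p)\om/x,\]
and the dormant parts contribute at most $CW(p)Y_J(p)(1+\rho/x)$ to the sum $\sum_tE[G_tH_t;\tau>t]$.

For the other terms of $H_t$, apply Lemma \ref{marks} with $\eta=\delta_J$ and the large parts of $p$ marked. Then $Y_J(X_t)\le Y_J(p)+D_t$. Summation by parts gives $x\sum_te^{-cxt}E[D_t^2]\le C(x2^J+\eps)\le C\eps$. Together with \eqref{count} and Jensen's inequality, this yields
\begin{gather*}
x\sum_te^{-cxt}\big(\|Y_J(X_t)\|_2+x2^J+x\|N_t\|_2\big)\le C\vt(p),\\
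x\sum_te^{-cxt}\|\vt(X_t)\|_2\le C\vt(p)^{1/2}.
\end{gather*}
Inserting these bounds into \eqref{tele}, we obtain
\[|w_n(p)-w_n(q_0)|\le\frac mx\big(C\vt(p)+C\vt(p)^{1/2}1_{m<x}+\oo\big)(x+\rho)W(p)\om.\]
The vector $\pi_0$ is supported on the large parts. By Lemma \ref{macro}, passing from $q_0$ to $p+m(\mathbf e_1-\mathbf e_0)$ costs $\oo\,mB$. The choice $m=x$ gives \eqref{sp1}. Dividing by $m$ and letting $m\to0$ gives \eqref{sp2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $x=p_i\le p_j$ and $\om=\om_n(p,x)$. We bound the ratio of each left side of \eqref{norm}, for $g=w_n$, to $(x+\rho)W(p)\om$. If $x>x_0$, both ratios are $\oo$ by Lemma \ref{macro}. So let $x\le x_0$.

\smallskip\noindent 1) {\it Clean $p$.}
We show that both ratios are at most $C\eps^{1/4}+\oo$. If part $j$ is large, this is Lemma \ref{spread}. Otherwise let $1$ be a large part, and write $\partial_i-\partial_j=(\partial_i-\partial_1)-(\partial_j-\partial_1)$. The first term is bounded by \eqref{sp2}. For the second use \eqref{sp2} if $p_j\le x_0$, and Lemma \ref{macro} if $p_j>x_0$. This gives
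\[|(\partial_j-\partial_1)w_n(p)|\le(C\eps^{1/4}+\oo)(1+\rho/x)W(p)\om.\]
To reach $M_{ij}p$, first pass to $M_{i1}p$ using \eqref{sp1}, and then move the mass $x$ from part $1$ to part $j$. The intermediate partitions are clean, and their weights are at most a constant times those of $p$. So the last bound holds along the way, and we integrate it.

\smallskip\noindent 2) {\it Dusty $p$, the derivative.}
Apply \eqref{grad} with $u=\mathbf e_i-\mathbf e_j$. By \eqref{row2}, its last two terms are $\oo W(p)\om$. Choose an element of mass uniformly in each of the parts $i$ and $j$. Then $\Phi u$ is the average of $\mathbf e_{i'}-\mathbf e_{j'}$, where $i',j'$ are the parts of $X_1$ containing these elements. If both have size at least $x$, we use \eqref{norm} and \eqref{drift}. This case contributes at most $(e^{-3c_0}+o(1))(1+\rho/x)W(p)\om$.

Otherwise a part $k\in\{i,j\}$ was split, and the chosen element fell into a fragment of size $\zeta p_k<x$. Given the split, it does so with probability $\zeta$. Since $p_k\zeta(1+\rho/(\zeta p_k))\le x+\rho$, this case contributes at most
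\[C(x+\rho)W(p)\sum_{k\in\{i,j\}}p_k\int\om_n(S_k^\xi p,\xi p_k)\,d\si(\xi)\le C(x_0+\rho)W(p)\om,\]
by Lemma \ref{excess}(a). The ratio is therefore at most $e^{-3c_0}+Cx_0+\oo$.

\smallskip\noindent 3) {\it Dusty $p$, the merge.}
Let $q=M_{ij}p$. The term $|f_n(q)-f_n(p)|$ is $o(1)xW(p)\om$. Make one step $X_1$ from $p$ and one step $X_1'$ from $q$. Use the same two sampled elements of mass, the same acceptance variables and the same $\xi$. We estimate $E|w_{n-1}(X_1')-w_{n-1}(X_1)|$.

If a sampled element lies in part $i$, pass from $X_1$ to $X'_1$ through $p$ and $q$. By \eqref{row2} and \eqref{norm}, this event contributes at most $Cx(x+\oo)W(p)\om$.

If no sampled element lies in part $i$ and part $j$ is not split, then $X_1'$ arises from $X_1$ by merging part $i$ with a part of size at least $x$. If part $j$ is split, we merge part $i$ with the larger fragment, and then move the mass $\xi x$ to the smaller one. The larger fragment has size at least $x/2$. It has size at least $x$, except on an event of probability at most $4x^2$. By \eqref{norm}, \eqref{drift} and Lemma \ref{excess}(a), the merges in these two cases contribute at most
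\[(e^{-3c_0}+Cx_0+o(1))(x+\rho)W(p)\om.\]
Moving the mass $\xi x$ costs at most
\[C\xi x\big(1_{\xi p_j<x_0}+\oo+\rho/(\xi p_j)\big)W(p)\,\om_n(S_j^\xi p,\xi p_j),\]
by \eqref{norm} and Lemma \ref{macro}. Multiply by $p_j^2$ and integrate over $\xi$. By Lemma \ref{excess}(a), the result is at most $Cx(x_0+\oo)W(p)\om$. So the ratio is again at most $e^{-3c_0}+Cx_0+\oo$.

\smallskip
Altogether,
\[\|w_n\|_n\le\max(C\eps^{1/4},\,e^{-3c_0}+Cx_0)+\oo.\]
Choose $\eps$ with $C\eps^{1/4}<1$. This fixes $c_0$. Choose $J$, and then $x_0\le\eps2^{-J}$ with $e^{-3c_0}+Cx_0<1$. Finally take $\rho$ small, and then $\La$ large.
\end{proof}

\section{Rates of convergence}\label{rates}

From now on, constants may also depend on the parameters chosen in Proposition \ref{key}.

\begin{proof}[Proof of Theorem \ref{memory}]
Let $f$ be smooth and $1$-Lipschitz. After subtracting a constant, $|f|\le2$. Given signs $\epsilon_0,\dots,\epsilon_L$, put $f_{-k}=\epsilon_kf$ for $0\le k\le L$, and $f_n=0$ otherwise. Let $w_n=\sum_{k\le n}K^{n-k}f_k$. These functions are smooth, and $w_n=\sum_{k=0}^L\epsilon_kK^{n+k}f$ for $n\ge0$.

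For each $N$, the number $H=\sup_{n\le N}\|w_n\|_n$ is finite, since the weights in \eqref{norm} are bounded below for $n\le N$. If $H\ge2\La$, then Proposition \ref{key} applied to $w_n/H$ gives $H\le H_0H$, which is absurd. So $\|w_n\|_n\le2\La$ for all $n$, all $L$ and all signs. Choosing the signs suitably and letting $L\to\infty$, we get from \eqref{norm} and \eqref{row}, for $p\in S$ and $n\ge1$,
\begin{align}
\sum_{k\ge n}|K^kf(M_{ij}p)-K^kf(p)|&\le CW(p)\,\om_n(p,p_i\wedge p_j),\label{f1}\\
\sum_{k\ge n}|K^{k+1}f(p)-K^kf(p)|&\le CW(p)\,b_n(p).\label{f2}
\end{align}

These bounds extend to all $1$-Lipschitz $f$. Indeed, extend $f$ to a symmetric $1$-Lipschitz function of nonnegative summable sequences. Let $U_i$ be independent variables with a common smooth density supported in $[1,2]$. The functions $p\mapsto E\,f(((p_i-\eta U_i)_+)_i)$ are smooth and $1$-Lipschitz, and converge boundedly to $f$ as $\eta\to0$.

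For fixed $p\in S$ the right side of \eqref{f1} is $O(\ell(n))$. Every finite partition is joined to $\bar p$ by finitely many merges, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
1) {\it Convergence and the upper bound.}
Assume (i), and let $f$ be $1$-Lipschitz. By \eqref{f2}, $K^nf(p)$ converges for each $p\in S$. By Theorem \ref{memory}, the limit $c_f$ does not depend on $p$. Thus
\begin{equation}\label{upper}
|K^nf(p)-c_f|\le CW(p)\Big(\ell(n)Z_s(p)+\sum_ip_i(1+np_i)^{-a-1}\Big),
\end{equation}
with $s=(a-1/4)_+$. This extends to all $p\in\Omega_1$. To see this, merge all parts beyond the $k$-th with the largest one, which does not increase the right side, and let $k\to\infty$ using the continuity of $K^nf$. Under (ii), the right side of \eqref{upper} is $O(\ell(n))$, by \eqref{potter} and a dyadic decomposition.

For any $\si$ and $p$, some rate function satisfies both (i) and (ii). Hence $K^nf\to c_f$ everywhere on $\Omega_1$. By dominated convergence, $\int f\,d\mu=c_f$ for every invariant probability measure $\mu$. Such a measure exists by \cite[Theorem 6]{MZZ}. This proves (a), and shows that (i) and (ii) imply (iii).

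\smallskip\noindent 2) {\it A lower bound.}
Under $\mu$, the expected numbers of parts in $(\eta,\delta]$ created and destroyed in one step are equal. Therefore
\[\beta_s\int\sum_ip_i^2\,\si[(\eta/p_i,\delta/p_i]]\,d\mu(p)\le2\int Y(p,\delta)\,d\mu(p).\]
Letting $\eta\to0$ gives $\int Y(\cdot,\delta)\,d\mu\ge cF(\delta)$ with $c>0$. The function $h_\delta(p)=\sum_i\min(p_i,(2\delta-p_i)_+)$ is $1$-Lipschitz, and $Y(\cdot,\delta)\le h_\delta\le Y(\cdot,2\delta)$. The mass $Y(X_t,2\delta)$ increases only when a fragment of size at most $2\delta$ is created, and then by at most $4\delta$. Hence
\[E[h_\delta(X_n)]\le Y(p,2\delta)+4\delta\sum_{t<n}E\sum_kX_{t,k}^2F(2\delta/X_{t,k}).\]
Call $u\ge0$ {\it admissible} for $p$ if $\sup_tE[Z_u(X_t)]<\infty$. For $\delta\le1$ put
\[F_u(\delta)=\sup_{\delta\le x\le1}(\delta/x)^{1+u}F(x).\]
Then $F(2\delta/y)\le(2/y)^{1+u}F_u(\delta)$ for $y\le1$. So for admissible $u$, all $n$ and all $\delta\le1$,
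\begin{equation}\label{lower}
cF(\delta)\le\int Y(\cdot,\delta)\,d\mu\le d_n(p)+Y(p,2\delta)+Cn\delta F_u(\delta),
\end{equation}
where $C$ may depend on $p$ and $u$. The value $u=0$ is always admissible. By \eqref{dust2} and $W\ge1$, the value $u$ is admissible whenever $Z_{u'}(p)<\infty$ and $\int\xi^{-u'}d\si(\xi)<\infty$ for some $u'>u$. In particular, by \eqref{potter},
\begin{equation}\label{adm}
\text{under (i) and (ii), $u=(a-\tfrac12)_+$ is admissible and $F_u(\delta)\le C\ell(1/\delta)$.}
\end{equation}

\smallskip\noindent 3) {\it {\rm(ii)} and {\rm(iii)} imply {\rm(i)}.}
Let $u$ be admissible. Take $n=\lfloor c'/\delta\rfloor$ in \eqref{lower}, with $c'$ small. This gives $F(\delta)\le C\ell(1/\delta)+F_u(\delta)/2$ for small $\delta$, and hence, with a larger $C$, for all $\delta\le1$. Since $(\delta/x)^{1+u}F_u(x)\le F_u(\delta)$ for $x\ge\delta$, it follows that
\[F(\delta)\le F_u(\delta)\le2C\sup_{\delta\le x\le1}(\delta/x)^{1+u}\ell(1/x).\]
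If $1+u>a$, the right side is $O(\ell(1/\delta))$ by \eqref{potter}, which is (i). If $1+u\le a$, it is $O(\delta^{u+7/8})$. In that case $u+1/2$ is admissible, as we see by taking $u'=u+3/4$ and using (ii). Starting from $u=0$, we reach the first case after finitely many steps.

\smallskip\noindent 4) {\it {\rm(i)} and {\rm(iii)} imply {\rm(ii)}.}
Apply \eqref{lower}, \eqref{adm} and step 1 to $\bar p$, with $n=\lceil1/\delta\rceil$. This gives $\int Y(\cdot,\delta)\,d\mu=O(\ell(1/\delta))$. For $n\ge2$, a part of $p$ of size at most $1/n$ is intact at time $n$ with probability at least $(1-1/n)^{2n}\ge1/16$. Thus
\[\tfrac1{16}Y(p,1/n)\le E[h_{1/n}(X_n)]\le d_n(p)+\int Y(\cdot,2/n)\,d\mu=O(\ell(n)).\]

\smallskip\noindent 5) {\it Proof of {\rm(c)}.}
The upper bound is contained in (b). For the lower bound, take $\delta=c'/n$ in \eqref{lower} and use \eqref{adm}. Since $F(\delta)\asymp\ell(1/\delta)$ and $Y(p,2\delta)=o(\ell(1/\delta))$, the last two terms of \eqref{lower} sum to at most $cF(\delta)/2$ if $c'$ is small and $n$ is large. Hence $d_n(p)\ge cF(c'/n)/2\asymp\ell(n)$.
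\end{proof}

\section{Concluding remarks}\label{remarks}

\noindent
1) The pair $\beta_m=\beta_s=1$ cannot be included in Theorem \ref{main}. In that case the number of parts changes parity at every step. If also $\int x^{-1}d\si(x)<\infty$, then $\mu[\{\bar p\}]>0$ by \cite[Theorem 8]{MZZ}. The measures $K^n(\bar p,\cdot)$ then have uniformly bounded densities with respect to $\mu$. Weak convergence would imply convergence on every Borel set, which the parity forbids. The theorem does apply to $(1+K_{\si,1,1})/2=K_{\si,1/2,1/2}$, which has the same invariant measures. So uniqueness holds for all parameters, as conjectured in \cite[Section 6]{MZZ}. We prove no rate for the kernel $K_{\si,1,1}$ itself.

\smallskip\noindent
2) By \eqref{upper} and the formula for $W$, the constant in (iii) is uniform over all $p$ which satisfy (ii) for all $n$ with a given constant. No rate is uniform over all of $\Omega_1$, since the initial parts may be arbitrarily small. We have not tried to optimize the constants.

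\smallskip\noindent
3) If $F$ vanishes faster than every power, as for $\si=\delta_{1/2}$, Theorem \ref{main} shows that $d_n(\bar p)$ decays faster than every power, but does not give its order. In this regime, and also when $F$ oscillates strongly, small parts may be produced mainly by several successive splits. Then $F$ alone should no longer be the right quantity. We expect the following.

\begin{conjecture}
Let $\varphi(t)=\int\sum_ip_ie^{-tp_i}\,d\mu(p)$. For every $\si$ and every $(\beta_m,\beta_s)\ne(1,1)$ there is $C$ such that $C^{-1}\varphi(Cn)\le d_n(\bar p)\le C\varphi(n/C)$ for all $n$.
\end{conjecture}

\end{document}
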